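\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title[Almost global existence of sound waves]{Almost global existence of sound waves for the one-dimensional compressible Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q31, 37K45, 37K55}
\keywords{Compressible Euler equations, shock formation, Birkhoff normal form}

\begin{abstract}
In a closed tube of gas with constant entropy, a sound wave of size $\e$ forms a shock in a time of order $\e^{-1}$. We prove that for every smooth non-constant entropy profile, and almost every value of its amplitude, all sufficiently regular perturbations of size $\e$ of the gas at rest stay small and free of shocks up to time $\e^{-N}$, for any $N$.
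\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider the compressible Euler equations for an ideal gas in a closed tube,
\begin{align}\label{euler}
v_t-u_x=0,\qquad u_t+p_x=0,\qquad S_t=0,\qquad p=e^Sv^{-\gamma},
\end{align}
where $\gamma>1$, $x\in[0,\ell]$ is the mass coordinate, and $u=0$ at $x=0,\ell$. The unknown $U=(v,u,S)$ consists of the specific volume, the velocity and the entropy. We extend $v,S$ evenly and $u$ oddly to $2\ell$-periodic functions. Smoothness and Sobolev norms always refer to these extensions. We ask how long a small disturbance of a gas at rest can last without forming a shock.

A gas at rest has constant pressure, but its entropy is arbitrary. As is usual in acoustics, we describe the entropy as a function of the travel time $y$ of sound from the left wall. A \emph{profile} is a smooth, even, $2\pi$-periodic function $\cS(y)$. For an \emph{amplitude} $\theta\in\R$, define the rest state $U_\theta=(\bar v,0,\bar S)$ by
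\begin{align*}
x(y)=\sqrt\gamma\int_0^ye^{-\theta\cS/(2\gamma)}dy',\qquad \ell=x(\pi),\qquad \bar S(x(y))=\theta\cS(y),\qquad \bar v=e^{\bar S/\gamma}.
\end{align*}
Up to the scaling symmetries of \eqref{euler}, every smooth rest state has this form.

For constant entropy the answer goes back to Riemann and Lax \cite{Lax}: a non-constant periodic disturbance of $(v,u)$ with fixed shape and size $\e$ breaks in a time of order $\e^{-1}$. For variable entropy, Chen, Young and Zhang \cite{CYZ} and Chen, Pan and Zhu \cite{CPZ} proved that shocks form when the initial compression exceeds a threshold depending on the entropy. This leaves open the behavior of weak waves.

There is long-standing evidence that weak waves behave differently, because entropy variations keep reflecting them. It comes from the asymptotic model of Majda, Rosales and Schonbek \cite{MR,MRS}, the smooth solutions of that model found by Pego \cite{Pego}, and the computations of Shefter and Rosales \cite{SR}. For the full equations with periodic data near a constant state, Qu and Xin \cite{QX} reached times of order $\e^{-2}$ with weak solutions, which may contain shocks. The closest result on shock-free motion is due to Temple and Young \cite{TY}. We will not use it, and we summarize it as follows.

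\begin{theorem}[Temple and Young]\label{thmTY}
If the frequency of a linear sound mode of a rest state is not a rational multiple of any other such frequency, then that mode perturbs to a one-parameter family of time-periodic solutions of \eqref{euler} without shocks.
\end{theorem}

These solutions require special initial data. For general small data we know of no earlier lower bound on the smooth lifespan beyond the order $\e^{-1}$ of the local theory. We prove

\begin{theorem}\label{mainthm}
Let $\cS$ be any non-constant profile. There is a set $\mathcal P\subset\R$ of full measure with the following property. For every $\theta\in\mathcal P$ and all integers $N\geq1$, $\sigma\geq4$, there exist $s_0$, $C$ and $\e_0>0$ such that, if
\begin{align*}
\|U(0)-U_\theta\|_{H^{s_0}}\leq\e\leq\e_0,
\end{align*}
then the solution of \eqref{euler} exists in $H^{s_0}$ for $|t|\leq\e^{-N}$, and
\begin{align*}
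\|U(t)-U_\theta\|_{H^\sigma}\leq C\e\qquad\mbox{for }|t|\leq\e^{-N}.
\end{align*}
\end{theorem}

All three unknowns may be perturbed, and $\theta$ may be arbitrarily small. The hypothesis on $\cS$ is sharp by Lax's theorem, which also shows that $0\notin\mathcal P$. The theorem does not assert global existence, and it controls a lower norm than the one assumed for the data.

The starting idea comes from the work of Faou, Gauckler and Lubich \cite{FGL} and Wilson \cite{W} on plane waves of the nonlinear Schr\"odinger equation. That equation, like \eqref{euler}, is completely resonant and has no external parameter. They fix a conserved quantity, the mass, and use it to remove the neutral mode. The same quantity then serves as a single parameter that makes the remaining frequencies nonresonant, so that the normal form theory of Bambusi and Gr\'ebert \cite{BG} applies. Here the conserved quantity is the entropy.

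Two obstacles arise. First, the frequencies in \cite{FGL,W} are explicit, while ours are Sturm--Liouville eigenvalues for an arbitrary profile. We continue them to complex $\theta$, where they permute, a phenomenon familiar from Bender and Wu \cite{BW}. This turns any linear relation among frequencies into a relation among very high ones, which asymptotic analysis excludes.

Second, \eqref{euler} is quasilinear. Almost global existence for quasilinear equations with explicit frequencies was obtained by Delort \cite{D} and Berti and Delort \cite{BD}. We use instead the splitting into low and high modes developed for semilinear equations by Bernier, Faou and Gr\'ebert \cite{BFG}; see also \cite{BBGI}. We combine it with an energy whose weight is a density carried by the characteristics. This weight replaces the changes of variables that straighten the leading operator in \cite{BD,BFPT}.

\section{Functional Setting}

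Fix $N$ and $\sigma$. With $\delta>0$ to be chosen, set
\begin{align*}
M=3(\sigma+1)(N+1),\qquad r=3M,\qquad K_0=\e^{-\delta},\qquad K_{i+1}=K_i^{r+1}\quad(0\leq i\leq3).
\end{align*}
We write $A\prec B$, $B\succ A$ or $A=O_\prec(B)$ if $|A|\leq C\e^{-\kappa\delta}B$ for small $\e$. Here $C$ is independent of $\e$, and $\kappa$ is independent of both $\e$ and $\delta$. Thus $K_i\prec1$. Only finitely many exponents $\kappa$ will occur, and we choose $\delta$ so that $\kappa\delta\leq1/4$ for all of them. Then $A\prec B$ implies $|A|\leq\e^{-1/3}B$ for small $\e$.

\begin{definition}
The space $h^a$ consists of the complex sequences $z=(z_n)_{n\geq1}$ with
\begin{align*}
\|z\|_a^2:=\sum_{n\geq1}n^{2a+1}|z_n|^2<\infty .
\end{align*}
The projections onto $n\leq K$ and $n>K$ are denoted by $\Pi_{\leq K}$ and $\Pi_{>K}$.
\end{definition}

A Hamiltonian $P$ has the vector field $(X_P)_n=-i\partial P/\partial\bar z_n$, and $\{P,\chi\}=dP[X_\chi]$. Analyticity refers to $z$ and $\bar z$ as independent variables. For $\bj=((n_1,\iota_1),\dots,(n_d,\iota_d))$ with $\iota_i=\pm1$, let $z_\bj=\prod z_{n_i}^{\iota_i}$, where $z_n^{+1}=z_n$ and $z_n^{-1}$ stands for $\bar z_n$.

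\begin{definition}
A real homogeneous polynomial $P=\sum P_\bj z_\bj$ of degree $d\geq3$ has \emph{type} $m\in\{0,1\}$ if, for every $A>0$,
\begin{align*}
|P_\bj|\prec(n_1\cdots n_d)^{m/2}\sum_{\pm}\langle n_1\pm n_2\pm\dots\pm n_d\rangle^{-A},
\end{align*}
with $\kappa$ independent of $A$.
\end{definition}

\begin{lemma}\label{types}
Let $\chi$ have type $0$ and degree $d$, and let $P$ have type $1$ and degree $d'$.
\begin{enumerate}
\item For each $a\geq1$, $X_\chi$ is given by a multilinear map $(h^a)^{d-1}\to h^a$ of norm $\prec1$, with $\kappa$ independent of $a$.
\item $\sum_\bj|P_\bj||z^{(1)}_{n_1}|\cdots|z^{(d')}_{n_{d'}}|\prec\|z^{(1)}\|_1\cdots\|z^{(d')}\|_1$.
\item $\{P,\chi\}$ has type $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend the sequences $|z_n|$ evenly to $\Z$. Then $X_\chi$ is dominated by their convolution with $\langle k\rangle^{-A}$. Since $\ell^2(\Z)$ with weight $\langle k\rangle^{a+1/2}$ is a convolution algebra, (1) follows. Part (2) follows from $\sum n^{1/2}|z_n|\leq C\|z\|_1$.

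A coefficient of $\{P,\chi\}$ is a sum over one contracted index $n$. If $k$ and $k'$ are signed sums of the other indices of $\chi$ and $P$, then
\begin{align*}
\sum_{n\geq1}n^{1/2}\langle k-n\rangle^{-A-3}\langle k'-n\rangle^{-A-3}\leq C\langle k\rangle^{1/2}\langle k-k'\rangle^{-A}.
\end{align*}
Finally, $\langle k\rangle$ is at most a constant times the product of the other indices of $\chi$. This gives (3).
\end{proof}

\begin{lemma}\label{tail}
Suppose that a map $T$ satisfies $\|T(z)\|_a\prec(1+\|z\|_{a+1})^r$ for every integer $a\geq\sigma$, with $\kappa$ independent of $a$. Then for $\|z\|_\sigma\leq1$ and $0\leq i\leq3$,
\begin{align*}
\|\Pi_{>K_{i+1}}T(\Pi_{\leq K_i}z)\|_\sigma\prec\e^r.
\end{align*}
\end{lemma}

\begin{proof}
Taking $a=\sigma+A$ bounds the left side by $C_A\e^{-\kappa\delta}K_{i+1}^{-A}K_i^{r(A+1)}=C_A\e^{-\kappa\delta}K_i^{r-A}$. Choose $A\geq r+r/\delta$.
\end{proof}

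\section{Reduction and Diagonalization}\label{secred}

System \eqref{euler} is symmetrizable hyperbolic. It is locally well posed in $H^s$ for integers $s\geq2$, and a solution continues in $H^s$ as long as it is bounded in $C^1$ and $v$ stays away from zero \cite[Chapter 2]{Majda}. By approximation, it suffices to prove the bound of Theorem \ref{mainthm} as an a priori estimate for smooth solutions.

The function $S(x)$ and the length $\int_0^\ell v\,dx$ of the tube are conserved. We expand around the rest state that has the same values of both. Let $p_*$ be the constant for which $v_*=(e^S/p_*)^{1/\gamma}$ satisfies $\int_0^\ell(v-v_*)\,dx=0$. Put
\begin{align*}
Z=(\gamma p_*/v_*)^{1/2},\qquad T_*=\int_0^\ell\frac{dx}{Z},\qquad y=\frac{\pi}{T_*}\int_0^x\frac{dx'}{Z},
\end{align*}
and use $\pi t/T_*$ as the new time. Define
\begin{align*}
\xi=Z^{3/2}(v-v_*),\qquad\eta=Z^{1/2}u,\qquad b=\frac{Z_y}{2Z},\qquad D=\partial_y-b,\qquad D^*=-\partial_y-b.
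\end{align*}
Then \eqref{euler} becomes the following system on $\R/2\pi\Z$:
\begin{align}\label{sys}
\xi_t=D\eta,\qquad\eta_t=-D^*G(y,\xi),
\end{align}
where
\begin{align*}
G(y,\xi)=Z^{-1/2}\big(p_*-e^S(v_*+Z^{-3/2}\xi)^{-\gamma}\big)=\xi+O(\xi^2).
\end{align*}
The functions $\xi,G$ are even in $y$, and $\eta,b$ are odd. The choice of $p_*$ makes $\xi$ orthogonal to $Z^{-1/2}$, which spans $\ker D^*$. So all the neutral modes have been removed.

For the state $U_\theta$ itself, $T_*=\pi$ and
\begin{align*}
b=\theta q,\qquad q:=-\cS'/(4\gamma).
\end{align*}
Note that $q(0)=0$ and $q\not\equiv0$. For data as in Theorem \ref{mainthm} we have $T_*=\pi+O(\e)$, $v_*=\bar v+O(\e)$ in $H^{s_0}$, and $b=\theta q+O(\e)$ in $C^{s_0-3}$. The argument will use only finitely many derivatives of $b$ and $G$, their number depending on $N,\sigma,\delta$. Its constants are therefore uniform in the data once $s_0$ is large.

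Let $0<\omega_1^2<\omega_2^2<\cdots$ be the Dirichlet eigenvalues of $D^*D=-\partial_y^2+b^2+b'$ on $(0,\pi)$. Let $\psi_n$ be the normalized eigenfunctions, extended oddly. The even functions $\varphi_n=D\psi_n/\omega_n$ are normalized eigenfunctions of $DD^*=-\partial_y^2+b^2-b'$. Together with $Z^{-1/2}$ they form an orthogonal basis of $L^2(0,\pi)$. Write
\begin{align*}
\xi=\sum\xi_n\varphi_n,\qquad\eta=\sum\eta_n\psi_n,\qquad z_n=\frac{\xi_n+i\eta_n}{\sqrt{2\omega_n}}.
\end{align*}
Since $\omega_n^2=n^2+O(1)$, ellipticity shows that $\|z\|_a$ is equivalent to $\|\xi\|_{H^a}+\|\eta\|_{H^a}$ for integers $a\geq0$. System \eqref{sys} is $\dot z=X_H(z)$, with
\begin{align*}
H=\int_0^\pi\Big(\frac{\eta^2}2+\int_0^\xi G(y,\xi')\,d\xi'\Big)dy=H_2+O(z^3),\qquad H_2=\sum\omega_n|z_n|^2.
\end{align*}
The field $X_H$ is smooth from a neighborhood of zero in $h^{a+1}$ to $h^a$.

\begin{lemma}\label{taylor}
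The Taylor terms of $H$ of degree $d\geq3$ have type $1$.
\end{lemma}

\begin{proof}
Each coefficient is $(\omega_{n_1}\cdots\omega_{n_d})^{1/2}$ times the integral over the circle of $\varphi_{n_1}\cdots\varphi_{n_d}$ against a smooth function. It is therefore enough to show that $|\hat\varphi_n(k)|\leq C_A\langle|k|-n\rangle^{-A}$. With $W=b^2-b'$, the eigenvalue equation gives
\begin{align*}
\langle|k|-n\rangle\,|\hat\varphi_n(k)|\leq C|\hat\varphi_n(k)|+|(\hat W*\hat\varphi_n)(k)|.
\end{align*}
Convolution with $\hat W$ is bounded on $\ell^2$ with weight $\langle|k|-n\rangle^A$, uniformly in $n$. The claim follows by induction on $A$.
\end{proof}

We denote by $\omega_n(\theta)$ the frequencies of $U_\theta$. Their squares are the Dirichlet eigenvalues of
\begin{align*}
L_\theta=-\partial_y^2+V_\theta,\qquad V_\theta=\theta^2q^2+\theta q'.
\end{align*}
These eigenvalues are simple and positive, so $\omega_n(\theta)$ is real analytic on $\R$. The min-max principle gives
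\begin{align}\label{close}
\sup_n|\omega_n-\omega_n(\theta)|\leq C\e.
\end{align}

\section{Normal Form}

\subsection{Formal Argument}

Put $\omega(\bj)=\sum\iota_i\omega_{n_i}$, so that $\{z_\bj,H_2\}=-i\omega(\bj)z_\bj$. We call $\bj$ \emph{balanced} if $z_\bj$ is a product of actions $|z_n|^2$. Removing an unbalanced monomial from $H$ requires a division by $\omega(\bj)$.

A second family of divisors governs the steepening of waves. Along a linear characteristic $y=y_0-t$, the function $z_\bj e^{iky}$ oscillates with frequency $\omega(\bj)+k$. When this frequency is nonzero, compression and rarefaction alternate along the characteristic and their effects do not accumulate. At $\theta=0$ we have $\omega_n=n$, and both families contain zeros.

\subsection{Nonresonance Condition}

\begin{definition}
The amplitude $\theta$ is \emph{nonresonant} if for every $r\geq1$ there are $\nu,\tau>0$ such that
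\begin{align*}
\Big|k_0+\sum_{1\leq n\leq K}k_n\omega_n(\theta)\Big|\geq\nu K^{-\tau}
\end{align*}
for all $K\geq1$ and all integers $k_0,k_1,\dots$ with $0<\sum_{1\leq n\leq K}|k_n|\leq r$.
\end{definition}

\begin{theorem}\label{resthm}
For every non-constant profile, the set $\mathcal P$ of nonresonant amplitudes has full measure.
\end{theorem}

The proof takes four lemmas. The first describes the high frequencies.

\begin{lemma}\label{wkb}
There are polynomials $a_j$ with $\deg a_j\leq j+1$ such that the following holds. For all $R$ and $J$, and for large $n$, $\omega_n(\theta)$ is analytic in the complex disc $|\theta|\leq R$, and there
\begin{align}\label{expansion}
\omega_n(\theta)=n+\sum_{j=1}^Ja_j(\theta)n^{-j}+O(n^{-J-1}).
\end{align}
Moreover, $\deg a_j=j+1$ for infinitely many $j$.
\end{lemma}

\begin{proof}
The potential $V_\theta$ is bounded on the disc. For large $n$, $L_\theta$ therefore has exactly one eigenvalue near $n^2$. It is analytic in $\theta$, and $\omega_n=n+O(1/n)$.

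The function $\exp\int_0^y(i\omega+f)$ solves $L_\theta\psi=\omega^2\psi$ when $f'+2i\omega f+f^2=V_\theta$. The formal solution $f=\sum_{j\geq1}f_j(i\omega)^{-j}$ is given by
\begin{align*}
2f_1=V_\theta,\qquad2f_{j+1}=-f_j'-\sum_{l=1}^{j-1}f_lf_{j-l}.
\end{align*}
So $f_j$ is a polynomial in $\theta$ of degree at most $j+1$. Truncate at $j=J$, and let $\psi_\pm$ be the resulting functions for $\omega=\pm\omega_n$. By Duhamel's formula, $\psi_+-\psi_-$ is within $O(n^{-J-1})$ of the exact solution with the same Cauchy data at $y=0$. That solution vanishes at $0$, and hence at $\pi$. It follows that $\sin\pi F(\omega_n)=O(n^{-J-1})$, where
\begin{align*}
F(\omega)=\omega+\frac1{i\pi}\sum_{j\leq J,\ j\text{ odd}}(i\omega)^{-j}\int_0^\pi f_j\,dy.
\end{align*}
Thus $F(\omega_n)=n+O(n^{-J-1})$, and inverting the series gives \eqref{expansion}.

Give each of $\theta,\omega,n$ weight one. Every term of $F$ has weight at most one. The same is then true of its inverse, so $\deg a_j\leq j+1$. The parts of weight exactly one are inverse to each other. That part of $f$ solves $2i\omega f+f^2=\theta^2q^2$. Hence that part of \eqref{expansion} is the expansion of $n\Omega(\theta/n)$, where $\Omega$ is the even analytic germ defined by
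\begin{align*}
\frac1\pi\int_0^\pi\sqrt{\Omega(s)^2-s^2q^2}\,dy=1,\qquad\Omega(0)=1.
\end{align*}
It remains to show that $\Omega$ is not a polynomial.

Suppose that it is, and put $m(t)=\frac1\pi\int_0^\pi\sqrt{t^2+q^2}\,dy$. For large $t$ the definition of $\Omega$ gives $\Omega(i/m(t))=t/m(t)$. By analyticity, $t=Q(m(t))$ for all $t>0$, where $Q(m)=m\,\Omega(i/m)$ is smooth near $m(0)>0$. Differentiating twice gives $m''=-Q''(m)(m')^3$. As $0<m'\leq1$, this is bounded as $t\to0$. On the other hand,
\begin{align*}
\pi m''(t)=\int_0^\pi\frac{q^2\,dy}{(t^2+q^2)^{3/2}}\longrightarrow\int_{[0,\pi]\cap\{q\neq0\}}\frac{dy}{|q|}=\infty,
\end{align*}
because $q$ is Lipschitz and vanishes somewhere but not everywhere. This is a contradiction.
\end{proof}

The second lemma is proved in Appendix \ref{appA}.

\begin{lemma}\label{nonconst}
None of the functions $\omega_n(\theta)$ is constant.
\end{lemma}

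The third lemma moves relations to high frequencies.

\begin{lemma}\label{monodromy}
Let $n_1,\dots,n_h$ be distinct, and suppose that $\sum k_i\omega_{n_i}(\theta)$ is constant. Then for every $n_*$ there are distinct $n_1',\dots,n_h'\geq n_*$ and signs such that $\sum\pm k_i\omega_{n_i'}(\theta)$ is constant.
\end{lemma}

\begin{proof}
Let $R\geq1$. For complex $|\theta|<R$, the spectrum of $L_\theta$ lies within $CR^2$ of $\{n^2\}$. Analytic perturbation theory \cite[Chapter VII]{Kato} gives an index $n_R\leq CR^2$ with two properties. The eigenvalues of index $n>n_R$ are simple, nonzero and analytic in the disc. The others have size $O(R^4)$ and are the roots of a monic polynomial with coefficients analytic in the disc.

All eigenvalues are simple and nonzero for real $\theta$. They are therefore simple and nonzero outside a closed discrete set $\mathcal B\subset\C\setminus\R$. Continuation along a loop in $\C\setminus\mathcal B$ based at $0$ sends each germ $\omega_n$ to $\pm\omega_{g(n)}$, where $g$ is a permutation of the indices. These permutations form a group $\mathcal G$.

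We claim that $\mathcal G$ has no finite orbit. If $O$ were one, the sums $s_l(\theta)=\sum_{n\in O}\omega_n(\theta)^{2l}$ would be single valued on $\C\setminus\mathcal B$. Continuing inside the disc of radius $R$ shows that they are $O(R^{4l})$ there. So they are polynomials.

Now let $\theta$ be real and large in modulus. Since $q(0)=0$, we have $V_\theta=O(|\theta|)$ on $[0,|\theta|^{-1/2}]$. Test functions supported in this interval give $\omega_n(\theta)^2\leq C_n|\theta|$. Hence $s_1$ has degree at most one. It is positive on $\R$, so it is constant. Then every $s_l$ is bounded on $\R$, and so is constant. It follows that $\omega_n$ is constant for $n\in O$, contrary to Lemma \ref{nonconst}. This proves the claim.

Neumann's separation lemma \cite{Neu} states that if a permutation group has no finite orbit, then any finite set is moved off any other finite set by some element of the group. Choose $g\in\mathcal G$ with $g(n_i)\geq n_*$ for all $i$, and continue the relation along the corresponding loop.
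\end{proof}

\begin{lemma}\label{transversal}
Fix $R$ and $r$. There is an integer $B$ with the following property. If $1\leq h\leq r$, $n_1<\dots<n_h$, and $k_i$ are integers with $0<|k_i|\leq r$, then $f=\sum k_i\omega_{n_i}(\theta)$ satisfies
\begin{align}\label{trans}
\max_{1\leq l\leq B}|f^{(l)}(\theta)|\geq(2n_h)^{-B}\qquad\mbox{for all }\theta\in[-R,R].
\end{align}
\end{lemma}

\begin{proof}
By Lemma \ref{wkb} and Cauchy's estimates,
\begin{align}\label{derivs}
|\omega_n^{(l)}(\theta)|\leq C_l/n\qquad(l\geq1,\ n\geq1,\ \theta\in[-R,R]).
\end{align}
We use induction on $h$. Suppose that $B'$ works for all sums with fewer than $h$ terms, and let $A$ be large in terms of $B',R,r$.

\emph{Case 1: $n_{i+1}\geq(2n_i)^A$ for some $i<h$.} At each $\theta$, the sum of the first $i$ terms has a derivative of order between $1$ and $B'$ of size at least $(2n_i)^{-B'}$. By \eqref{derivs}, the other terms change that derivative by at most half this amount. So \eqref{trans} holds.

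Outside Case 1 we have $n_h\leq(2n_1)^{A'}$ for a constant $A'\geq1$.

\emph{Case 2: $n_h\leq(2n_1)^{A'}$ and $n_1\geq n_*$, for a large $n_*$.} Choose $j_1>\dots>j_h$ with $\deg a_{j_l}=j_l+1$, and fix $J\geq A'hj_1$. The coefficient of $\theta^{j_l+1}$ in $\sum_{j\leq J}a_j(\theta)t^j$ is a polynomial
\begin{align*}
c_l(t)=\beta_lt^{j_l}+\mbox{higher powers of }t,\qquad\beta_l\neq0.
\end{align*}
Put $t_i=1/n_i$. For integers $e_1>\dots>e_h\geq0$, the determinant $\det(t_i^{e_l})$ is the Vandermonde determinant times a Schur polynomial. Since $t_1>\dots>t_h>0$, that Schur polynomial lies between its leading monomial $\prod t_l^{e_l-h+l}$ and a constant multiple of it.

Expand $\det(c_l(t_i))$ multilinearly. In each nonzero term other than the leading one, the exponents, after sorting, are at least $j_1,\dots,j_h$ respectively, and one of them is larger. Therefore
\begin{align*}
\det(c_l(t_i))=\beta_1\cdots\beta_h\det(t_i^{j_l})\,\big(1+O(1/n_1)\big).
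\end{align*}
The determinant on the right is a nonzero rational number with denominator at most $n_h^{hj_1}$. The entries $c_l(t_i)$ are bounded, so Cramer's rule gives
\begin{align*}
\max_l\Big|\sum_ik_ic_l(t_i)\Big|\geq c\,n_h^{-hj_1}.
\end{align*}
Thus the polynomial obtained by inserting \eqref{expansion} in $f$ has degree at most $J+1$ and a non-constant coefficient of at least this size. At every point of $[-R,R]$, one of its first $J+1$ derivatives has modulus at least $c'n_h^{-hj_1}$. The remainder and its derivatives are $O(n_1^{-J-1})$, which is negligible when $n_*$ is large. So \eqref{trans} holds.

\emph{Case 3: the remaining sums.} There are finitely many. If one were constant, Lemma \ref{monodromy} would produce a constant sum belonging to Case 1 or Case 2, which is impossible. So each is a non-constant analytic function, and its derivative vanishes to bounded order on $[-R,R]$. By compactness, \eqref{trans} holds for large $B$.
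\end{proof}

\begin{proof}[Proof of Theorem \ref{resthm}]
Fix $R,r$, let $f$ be as in Lemma \ref{transversal}, and write $n=n_h$. By \eqref{trans} and \eqref{derivs}, we can split $[-R,R]$ into $O(n^B)$ intervals, on each of which one fixed derivative has modulus at least $\frac12(2n)^{-B}$. Recall that if $|f^{(l)}|\geq\lambda$ on an interval, then $|f|\leq\beta$ on a subset of measure at most $C_l(\beta/\lambda)^{1/l}$. Hence, for $\beta\leq1$,
\begin{align*}
\big|\{\theta\in[-R,R]:|k_0+f(\theta)|\leq\beta\}\big|\leq Cn^{2B}\beta^{1/B}.
\end{align*}
For given $n$, this set is nonempty for only $O(n^r)$ pairs $(k_0,f)$. Take $\beta=\nu n^{-\tau}$ with $\tau=B(2B+r+2)$. The union of all these sets has measure $O(\nu^{1/B})$. Let $\nu\to0$, and then take the union of the resulting null sets over integers $R$ and $r$.
\end{proof}

From now on $\theta\in\mathcal P$. The choice of $\delta$ makes $\nu K_3^{-\tau}$ much larger than $\e$. By \eqref{close}, the frequencies of \eqref{sys} therefore satisfy
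\begin{align}\label{nr}
|\omega(\bj)+k|\succ1
\end{align}
for all $k\in\Z$ and all unbalanced $\bj$ of length at most $r$ with indices at most $K_3$.

\subsection{Normal Form Theorem}

We call an index $n$ \emph{high} if $n>K_1$. The choice of terms to be kept follows \cite{BFG}. The additional observation is that, although $X_H$ loses a derivative, the change of variables is bounded.

\begin{theorem}\label{normalform}
There is a canonical transformation $\Phi$ such that $\Phi^{\pm1}$ are analytic on balls of radius $\succ1$ in $h^{\sigma-1}$ and in $h^\sigma$, and the following hold for $\|w\|_\sigma\leq4\e$.
\begin{enumerate}
\item $\|\Phi^{\pm1}(w)-w\|_\sigma\prec\e^2$.
\item For $a\in\{\sigma-1,\sigma\}$ and $0\leq i\leq3$,
\begin{align}\label{tails}
\|\Pi_{>K_{i+1}}\Phi^{\pm1}(w)\|_a\prec\|\Pi_{>K_i}w\|_a+\e^r.
\end{align}
\item $H\circ\Phi=H_2+\mathcal Z+\mathcal R$, where $|d\mathcal R(w)[w']|\prec\e^r\|w'\|_\sigma$ and $\mathcal Z$ is a sum of polynomials of type $1$ and degree at most $r$. Each monomial of $\mathcal Z$ is balanced with no high index, or has exactly two high indices with opposite signs, or has at least three high indices.
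\end{enumerate}
\end{theorem}

\begin{proof}
Call a monomial \emph{removable} if it is of none of the three kinds in (3). A removable monomial is unbalanced and has at most two high indices, all of the same sign. If its degree is $d\leq r$, then
\begin{align}\label{gain}
|\omega(\bj)|\succ\max_in_i\succ(n_1\cdots n_d)^{1/2}.
\end{align}
Indeed, if $\max n_i\leq K_2$, the first inequality follows from \eqref{nr}. Otherwise the low frequencies contribute only $O(K_1)$, and $|\omega(\bj)|\geq\frac12\max n_i$. The second inequality holds because at most two indices exceed $K_1$.

Start from the Taylor polynomial $H^{\leq r}$ of $H$. Suppose that its terms of degree less than $d$ have been normalized, and that all terms other than $H_2$ have type $1$. For $d=3$ this is Lemma \ref{taylor}. Let $P$ be the removable part of degree $d$, and solve $\{H_2,\chi_d\}=-P$ by dividing coefficients by $\omega(\bj)$. By \eqref{gain}, $\chi_d$ has type $0$. Composition with the time-one flow of $\chi_d$ removes $P$ and leaves lower degrees unchanged. The new terms are iterated brackets of type $1$ polynomials with $\chi_d$, so they have type $1$ by Lemma \ref{types}(3).

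Let $\Phi$ be the composition of these flows for $3\leq d\leq r$. By Lemma \ref{types}(1), $\Phi^{\pm1}$ are analytic and $2$-Lipschitz on complex balls of radius $\succ1$, and (1) holds. Cauchy's estimates bound the differential of the Taylor remainder of $H^{\leq r}\circ\Phi$. Also $d(H-H^{\leq r})(z)=O(\|z\|_\sigma^r)$. This proves (3).

For (2), use the Lipschitz bound to replace $w$ by $\Pi_{\leq K_i}w$. Then replace $\Phi^{\pm1}$ by its Taylor polynomial of degree $r$, at a cost $O_\prec(\e^{r+1})$. This polynomial is built by composing the multilinear maps of the fields $X_{\chi_d}$. By Lemma \ref{types}(1), Lemma \ref{tail} applies to it.
\end{proof}

\subsection{Normal terms}

The terms in $\mathcal Z$ nearly preserve each low action, and also the super-action formed by all the high modes together.

\begin{proposition}\label{actions}
Let $z=\Phi(w)$ be a smooth solution with $\|w\|_\sigma\leq2\e$, and put $w^>=\Pi_{>K_1}w$. Then
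\begin{align*}
\Big|\frac d{dt}\|w^>\|_{-1/2}^2\Big|\prec\|w^>\|_\sigma^3+\e^r,\qquad\Big|\frac d{dt}|w_n|^2\Big|\prec\|w^>\|_\sigma^2+\e^r\quad(n\leq K_1).
\end{align*}
\end{proposition}

\begin{proof}
Let $I$ be either $\|w^>\|_{-1/2}^2=\sum_{n>K_1}|w_n|^2$ or a low action. Then $\|X_I(w)\|_\sigma\leq\|w\|_\sigma$. Since $\Phi$ is canonical, $\dot I=-d(H\circ\Phi)[X_I]$. The term $H_2$ and the balanced monomials contribute nothing, and $\mathcal R$ contributes $O_\prec(\e^r)$. When $I$ is the high super-action, the monomials with exactly two high indices of opposite signs also contribute nothing. Lemma \ref{types}(2) bounds the rest.
\end{proof}

\section{Dynamics}

Proposition \ref{actions} controls the high modes only in a weak norm. To exclude shocks we must control their derivatives. In this section $z$ is a smooth solution on $[0,T]$ with $\|z\|_\sigma\leq4\e$. Set
\begin{align*}
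\zeta=\Pi_{\leq K_3}z,\qquad z^>=z-\zeta,\qquad\mu=\|\Pi_{>K_2}z\|_{\sigma-1}+\e^r.
\end{align*}
Let $(\xi^<,\eta^<)$ and $(\xi^>,\eta^>)$ be the functions corresponding to $\zeta$ and $z^>$. The sound speed in \eqref{sys} is $c=G_\xi(y,\xi)^{1/2}=1+O(\e)$. Subscripts $t$ and $y$ on $c$ denote total derivatives.

We first construct a density that is almost conserved by one family of characteristics and remains close to $1$. Its existence says that these characteristics do not focus.

\begin{lemma}\label{density}
There is a real function $\rho(t,y)$, periodic in $y$, such that
\begin{align*}
|\rho-1|+|\rho_y|+|\rho_t|\prec\e,\qquad|\rho_t-(c\rho)_y|\prec\e^{N+1}+\mu.
\end{align*}
\end{lemma}

\begin{proof}
Let $Y=Y_1+\dots+Y_N$ be the Taylor polynomial of $\Pi_{\leq K_3}X_H(\zeta)$. Let $c^\flat=1+c_1+\dots+c_N$ be that of $G_\xi(y,\xi^<)^{1/2}$. Subscripts indicate the degree in $(\zeta,\bar\zeta)$. These polynomials have $O_\prec(1)$ monomials. Their coefficients are $O_\prec(1)$, in $H^{N+3}$ in the case of $c^\flat$. Moreover,
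\begin{align}\label{lowerr}
\|\dot\zeta-Y(\zeta)\|_\sigma+\|c-c^\flat\|_{C^1_y}\prec\e^{N+1}+\mu.
\end{align}

We look for $\rho=\rho_0+\dots+\rho_N$, where $\rho_0=1$ and, for $l\geq1$, $\rho_l=\sum\rho_\bj(y)\zeta_\bj$ has degree $l$ and zero mean in $y$. Regard the $Y_i$ as derivations in $(\zeta,\bar\zeta)$. The part of degree $l$ of $Y\rho-(c^\flat\rho)_y$ vanishes when
\begin{align*}
(Y_1-\partial_y)\rho_l=\sum_{i=1}^l(c_i\rho_{l-i})_y-\sum_{i=2}^lY_i\rho_{l+1-i}.
\end{align*}
By induction the right side has zero mean. The operator on the left multiplies $\zeta_\bj e^{iky}$ by $-i(\omega(\bj)+k)$, and only $k\neq0$ occurs. If $\bj$ is balanced, this factor has modulus $|k|\geq1$. Otherwise \eqref{nr} applies.

So there is a unique solution with zero mean. It is real, and its coefficients are $O_\prec(1)$ in $H^{N+3-l}$. Only terms of degree greater than $N$ remain in $Y\rho-(c^\flat\rho)_y$. Evaluating at $\zeta(t)$ and using \eqref{lowerr} proves the lemma.
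\end{proof}

\begin{theorem}\label{energy}
For $0\leq t\leq T$,
\begin{align*}
\|z^>(t)\|_\sigma^2\prec\|z^>(0)\|_\sigma^2+\mu(t)^2+\int_0^t\big(\e^{N+1}\|z^>\|_\sigma^2+\mu\|z^>\|_\sigma+\mu^2\big)\,dt'.
\end{align*}
\end{theorem}

\begin{proof}
We have
\begin{align*}
\dot z^>=X_H(z)-X_H(\zeta)+\Pi_{>K_3}X_H(\zeta)-\Pi_{\leq K_3}\big(X_H(z)-X_H(\zeta)\big).
\end{align*}
The last term is $O_\prec(\mu)$ in $h^\sigma$, because the projection recovers two derivatives at the cost $K_3^2$. In the preceding term we may replace $\zeta$ by $\Pi_{\leq K_2}z$, at a cost $O_\prec(\mu)$. We may then replace $X_H$ by its Taylor polynomial of degree $r$, at a cost $O_\prec(\e^r)$, and apply Lemma \ref{tail}. Hence
\begin{align}\label{higheq}
\dot z^>=X_H(z)-X_H(\zeta)+O_\prec(\mu)\qquad\mbox{in }h^\sigma.
\end{align}

The chain rule gives
\begin{align*}
\partial_y^\sigma(\partial_y+b)G(y,\xi)=c^2\partial_y^{\sigma+1}\xi+\big((\sigma+1)(c^2)_y+bc^2\big)\partial_y^\sigma\xi+\Gamma(\xi).
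\end{align*}
Here $\Gamma$ is a sum of smooth functions of $(y,\xi)$ times products of derivatives of $\xi$. Each derivative has order at most $\sigma-1$, and the total order is at most $\sigma+1$. Since $\sigma\geq4$, at most one factor has order $\sigma-1$. So $\Gamma$ is Lipschitz from a neighborhood of zero in $H^{\sigma-1}$ to $L^2$.

Put $E=\partial_y^\sigma\xi^>$, $Q=\partial_y^\sigma\eta^>$ and $\tilde E=\partial_y^{\sigma-1}\xi^>$. Subtract the last formula at $\xi^<$ from the one at $\xi$, and use $\|\xi^<\|_{H^{\sigma+1}}\prec\e$. Then \eqref{higheq} gives, up to errors $O_\prec(\mu)$ in $L^2$,
\begin{align*}
\tilde E_t=Q,\qquad E_t=Q_y-bQ,\qquad Q_t=c^2E_y+\big(2(\sigma+1)cc_y+bc^2\big)E.
\end{align*}
Up to the same errors, the functions $R_\pm=cE\pm Q$ satisfy
\begin{align*}
(\partial_t-c\partial_y)R_+=\lambda R_++(\lambda+bc)R_-,\qquad\lambda=\frac{c_t}{2c}+\Big(\sigma+\frac12\Big)c_y.
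\end{align*}

Choose the weight $\Lambda=c^{-1}\rho^{-2\sigma-1}$, which lies between $1/2$ and $2$. A direct computation and Lemma \ref{density} give
\begin{align*}
\Lambda_t-(c\Lambda)_y+2\lambda\Lambda=-(2\sigma+1)\frac\Lambda\rho\big(\rho_t-(c\rho)_y\big)=O_\prec(\e^{N+1}+\mu).
\end{align*}
Let $g=2\Lambda(\lambda+bc)$. By \eqref{sys} and Lemma \ref{density}, $g$, $g_t$ and $g_y$ are $O_\prec(1)$. Write $\mathcal J$ for the integrand in the statement. Integration by parts over the circle yields
\begin{align*}
\frac d{dt}\int\Lambda R_+^2&=\int gR_+R_-+O_\prec(\mathcal J),\\
\frac d{dt}\int g\tilde EQ&=\int g\,(Q^2-c^2E^2)+O_\prec(\mathcal J).
\end{align*}
In the second line we used $\|\tilde E\|_{L^2}\leq C\mu$. Since $R_+R_-=c^2E^2-Q^2$, the energy
\begin{align*}
\mathcal E=\int\big(\Lambda R_+^2+g\tilde EQ\big)\,dy
\end{align*}
satisfies $|\dot{\mathcal E}|\prec\mathcal J$.

Finally, $cEQ$ is odd in $y$, so $\int R_+^2=\int(c^2E^2+Q^2)$. Therefore $\|z^>\|_\sigma^2\leq C\mathcal E+O_\prec(\mu^2)$ and $|\mathcal E|\prec\|z^>\|_\sigma^2$. Integrating in time completes the proof.
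\end{proof}

\section{Conclusion}

We now prove Theorem \ref{mainthm}, with the set $\mathcal P$ of Theorem \ref{resthm}. Choose an integer $s\geq\sigma+r/\delta$, and then take $s_0$ large as in Section \ref{secred}. Constant factors in $\e$ and in the time variable can be absorbed by increasing $N$ by one at the outset. So we may assume that $\|z(0)\|_s\leq\e$. By reversibility it suffices to consider $t\geq0$.

Let $w=\Phi^{-1}(z)$. Since $\|\Pi_{>K_0}z(0)\|_\sigma\leq K_0^{\sigma-s}\e\leq\e^r$, Theorem \ref{normalform} gives
\begin{align*}
\|w(0)\|_\sigma\leq\tfrac54\e,\qquad\|w^>(0)\|_\sigma+\|z^>(0)\|_\sigma\prec\e^r.
\end{align*}
Suppose that on an interval $[0,T]$ with $T\leq\e^{-N}$,
\begin{align}\label{boot}
\|w\|_\sigma\leq2\e,\qquad\|w^>\|_\sigma\leq\e^M.
\end{align}
We will improve both bounds.

Proposition \ref{actions} and \eqref{boot} give
\begin{align}\label{drift}
\sum_{n\geq1}n^{2\sigma+1}\big||w_n(t)|^2-|w_n(0)|^2\big|\prec\e^{2M-N}.
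\end{align}
Hence $\|w\|_\sigma\leq\frac32\e$.

The same proposition gives $\|w^>\|_{-1/2}\prec\e^{(3M-N)/2}\leq\e^{4M/3}$. Interpolating with \eqref{boot}, we obtain
\begin{align*}
\|w^>\|_{\sigma-1}\prec\e^{M+\frac M{3(\sigma+1)}}=\e^{M+N+1}.
\end{align*}
By \eqref{tails}, it follows that $\mu\prec\e^{M+N+1}$ and $\|z^>\|_\sigma\prec\e^M$. Theorem \ref{energy} then gives $\|z^>\|_\sigma^2\prec\e^{2M+1}$. Applying \eqref{tails} to $\Phi^{-1}$ with $i=3$, we find
\begin{align*}
\|w^>\|_\sigma\leq K_4\|w^>\|_{\sigma-1}+\|\Pi_{>K_4}w\|_\sigma\prec\e^{M+1/2}.
\end{align*}
For small $\e$ this implies $\|w^>\|_\sigma\leq\frac12\e^M$.

By continuity and the continuation criterion, the solution exists and satisfies \eqref{boot} on $[0,\e^{-N}]$. Thus $\|z\|_\sigma\leq4\e$, that is, $\|v-v_*\|_{H^\sigma}+\|u\|_{H^\sigma}\leq C\e$. The differences $v_*-\bar v$ and $S-\bar S$ are $O(\e)$ in $H^\sigma$ and do not depend on time. Theorem \ref{mainthm} is proved. \qed

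The proof also shows that the energy of each tone persists. By \eqref{drift} and Theorem \ref{normalform}(1),
\begin{align*}
\sum_{n\geq1}n^{2\sigma+1}\big||z_n(t)|^2-|z_n(0)|^2\big|\leq\e^{5/2}\qquad\mbox{for }|t|\leq\e^{-N}.
\end{align*}

\appendix
\section{}\label{appA}

We prove Lemma \ref{nonconst}. Suppose that $\omega_n(\theta)=\omega$ for all real $\theta$. The eigenfunctions for $b=\theta q$ satisfy
\begin{align*}
\psi_n'=\theta q\psi_n+\omega\varphi_n,\qquad\varphi_n'=-\theta q\varphi_n-\omega\psi_n.
\end{align*}
So the argument $\alpha(y,\theta)$ of $\varphi_n+i\psi_n$ can be chosen to solve
\begin{align}\label{prufer}
\alpha'=\omega+\theta q\sin2\alpha,\qquad\alpha(0,\theta)=0,\qquad\alpha(\pi,\theta)=n\pi.
\end{align}
We will let $\theta\to+\infty$ and show that $\alpha(\pi,\theta)$ stays strictly above its limit, which contradicts \eqref{prufer}.

The angle crosses multiples of $\pi/2$ only upward. On an interval where $q\leq0$ put $\beta=\alpha$, and on one where $q\geq0$ put $\beta=\alpha+\pi/2$. In both cases
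\begin{align*}
\beta'=\omega-\theta|q|\sin2\beta,
\end{align*}
and we may shift $\beta$ by a multiple of $\pi$. Call a closed interval of positive length \emph{active} if $q$ has no zero in it. On a fixed active interval, two facts hold as $\theta\to+\infty$.
\begin{itemize}
\item[(a)] The length needed for $\beta$ to cross $[-\pi/2,0]$ tends to zero. Indeed, it is at most $\int_0^{\pi/2}(\omega+c\theta\sin2s)^{-1}ds$ for some $c>0$.
\item[(b)] Suppose that $-\pi/2\leq\beta\leq\pi/2-\vartheta$ at the left end, for a fixed $\vartheta>0$. Then at the right end $\beta>0$ for large $\theta$, and $\beta\to0$. Positivity follows from (a). Convergence follows because, for any $\vartheta'>0$, $\beta'\to-\infty$ uniformly while $\vartheta'\leq\beta\leq\pi/2-\vartheta$.
\end{itemize}

The integer $\lfloor2\alpha/\pi\rfloor$ is nondecreasing in $y$ and at most $2n$. By (a), for large $\theta$ it takes an even value on any given active interval where $q<0$, and an odd value on any where $q>0$. Hence $q$ changes sign at most $2n$ times.

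We can therefore split $[0,\pi]$ into finitely many intervals of two kinds. On those of the first kind, $q\equiv0$. On those of the second kind, $q$ does not change sign, does not vanish identically near either endpoint, and does not vanish identically on any subinterval longer than $1/(3\omega)$. Since $q\not\equiv0$, there is at least one interval of the second kind.

Call a point $y$ \emph{good} if $\alpha(y,\theta)$ converges as $\theta\to+\infty$ and is at least its limit for large $\theta$. Call it \emph{strictly good} if this inequality is strict. The point $0$ is good. Across an interval of the first kind $\alpha$ increases by a constant, so both properties pass from its left end to its right end.

Let $[y_0,y_1]$ be of the second kind, with $y_0$ good. We claim that $y_1$ is strictly good. Normalize the limit of $\beta(y_0)$ to lie in $[-\pi/2,\pi/2)$. For some $\vartheta\in(0,1/4)$ and all large $\theta$, we then have $-\pi/2\leq\beta(y_0)\leq\pi/2-2\vartheta$.

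Given $\vartheta'\in(0,1)$, choose finitely many successive active intervals in $[y_0,y_1]$ such that the first starts within $\vartheta/\omega$ of $y_0$, the gaps between them are at most $1/\omega$, and the last ends within $\vartheta'/\omega$ of $y_1$. Since $\beta'\leq\omega$ whenever $0\leq\beta\leq\pi/2$, we can apply (b) to each of them in turn. This gives
\begin{align*}
0<\beta(y_1)\leq\vartheta'+o(1).
\end{align*}
As $\vartheta'$ is arbitrary, the claim follows.

Passing through the intervals from left to right, we conclude that $\pi$ is strictly good. This contradicts \eqref{prufer}. \qed

\end{document}
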